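\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[A main conjecture at inert primes]{A main conjecture for CM elliptic curves on the Lubin--Tate character variety}
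\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over an imaginary quadratic field $K$ with complex multiplication by $\cO_K$, and let $p\geq 5$ be an inert prime of good reduction. We prove a main conjecture for the $p$-adic $L$-function of Katz, Boxall and Schneider--Teitelbaum: its divisor is the characteristic divisor of a Selmer group defined by the analyticity condition of Kisin and Ren. We also show that the $p$-Selmer group of $E$ has dimension at most $p/2+O(p/\log p)$. This extends to supersingular primes the bound of Coates, Liang and Sujatha for the corank of the Tate--Shafarevich group.
\end{abstract}

\maketitle

\section{Introduction}

A main conjecture in Iwasawa theory describes the zeros of a $p$-adic $L$-function in terms of Selmer groups. For an elliptic curve with complex multiplication by $K$ and Hecke character $\psi$, the most classical $p$-adic $L$-function interpolates the numbers $L(\overline\psi^k,k)$ as $k$ varies. When $p$ splits in $K$, this function is given by a measure, and its main conjecture, proposed by Coates and Wiles \cite{CW}, was proved by Rubin \cite{Ru2}. When $p$ is inert, Rubin proved a two-variable main conjecture which compares elliptic units with class groups and involves no $p$-adic $L$-function. It has led to main conjectures for signed $p$-adic $L$-functions on the cyclotomic line \cite{PR} and on the anticyclotomic line \cite{AH}, \cite{BKO}. These functions interpolate twists of $\psi$ by characters of finite order, so $k$ stays equal to $1$.

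Interpolation in $k$ at an inert prime goes back to Katz \cite{Ka1}, \cite{Ka2}, Rubin \cite{Ru1} and Boxall \cite{Box}. Schneider and Teitelbaum \cite[\S 5]{ST} realized it as a rigid analytic function on a curve, the character variety. Kings and Sprang \cite{KS} have recently extended this approach to totally imaginary fields. To our knowledge, no main conjecture has been available for the function of Schneider and Teitelbaum. One difficulty is that there is no ordinary filtration from which to define a Selmer group. Another is that characteristic ideals in two variables ignore pseudo-null modules, which can contribute after restriction to a curve. In this article we formulate such a main conjecture and prove it. The proof also gives the supersingular case of a theorem of Coates, Liang and Sujatha.

We introduce the notation needed to state the results. Let $E/K$ be an elliptic curve with complex multiplication by $\cO_K$. Let $\ff$ be the conductor of $\psi$, let $\Omega\cO_K$ be the period lattice of a global minimal model, and put
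$$c_k=(k-1)!\,\Omega^{-k}L(\overline\psi^k,k)\in K.$$
Let $p\geq5$ be inert in $K$ and prime to $\ff$. We write $F=K_p$, $\cO=\cO_F$, $q=p^2$ and $\pi=\psi(p\cO_K)$. The action on the Tate module gives an isomorphism
$$\kappa: G=\Gal(K(E[p^\infty])/K)\xrightarrow{\ \sim\ }\cO^\times,$$
by which we identify the two groups. The locally $F$-analytic characters of $G$ are the points of a smooth rigid analytic curve over $F$. Let $\omega$ be the restriction of $\kappa$ to the torsion subgroup $\Delta$ of $G$, and let $\fX_i$ be the component of the curve on which the characters restrict to $\omega^i$. \emph{Throughout, $i$ is an integer prime to $\#\cO_K^\times$.} We do not treat the other components. The character $\kappa$ of $E$ itself lies on $\fX_1$.

The $p$-adic $L$-function $\cL_p$ is the rigid analytic function on $\fX_i$ over $\bbC_p$ such that
\begin{equation}\label{interpolation}
\cL_p(\kappa^k)=\left(1-\frac{\pi^k}{q}\right)\varpi^{1-k}c_k
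\qquad (k\geq1,\ k\equiv i \bmod q-1),
\end{equation}
where $\varpi$ is a $p$-adic period of $E$.

Let $S$ be the set of primes dividing $p\ff$, let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$, and let $\iota$ be the non-trivial automorphism of $F/\bbQ_p$. For a finite-dimensional $F$-linear representation $V$ of $G_{K,S}$, we put
$$H^1_\an(F,V)=\ker\bigl(H^1(F,V)\to H^1(F,\bbC_p\otimes_{F,\iota}V)\bigr).$$
We let $\Sel_\an(V)$ be the inverse image of this subspace in $H^1(G_{K,S},V)$. If $V$ is $F$-analytic in the sense of Kisin and Ren \cite{KR}, then $H^1_\an(F,V)$ classifies the extensions of $F$ by $V$ which are again $F$-analytic. For a closed point $x$ of $\fX_i$, we put $A_{x,n}=\cO_{\fX_i,x}/\fm_x^n$, with $G$ acting by the universal character.

\begin{theorem}[= Theorem \ref{main}]
All zeros of $\cL_p$ on $\fX_i$ are algebraic over $F$. For every closed point $x$ of $\fX_i$ and all sufficiently large $n$, we have
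$$\ord_x\cL_p=\operatorname{length}_{A_{x,n}}\Sel_\an(A_{x,n}).$$
\end{theorem}

\begin{corollary}[= Corollary \ref{points}]
Let $x$ be a closed point of $\fX_i$, and put $V_x=A_{x,1}$. \\
i) We have $\ord_x\cL_p\geq\dim\Sel_\an(V_x)$, and $\cL_p(x)=0$ if and only if $\Sel_\an(V_x)\neq0$. \\
ii) If $x=\kappa^k\rho$ with $k\geq1$ and $\rho$ of finite order, then $\Sel_\an(V_x)$ is the Bloch--Kato Selmer group. In particular,
$$\ord_\kappa\cL_p\geq\operatorname{corank}_{\cO}\Sel_{p^\infty}(E/K).$$
\end{corollary}

For a CM elliptic curve over $\bbQ$, let $t_p$ be the corank of the $p$-primary part of the Tate--Shafarevich group. Coates, Liang and Sujatha \cite{CLS1}, \cite{CLS2} proved that $t_p\leq(\frac12+\epsilon)p$ for all large \emph{ordinary} primes $p$. We remove the restriction to ordinary primes.

\begin{theorem}[= Theorem \ref{sha}]
As $p$ runs over the inert primes $p\geq5$ of good reduction, we have
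$$\dim_{\bbF_q}\Sel_p(E/K)\leq 1+\ord_p(c_p)\leq\frac p2+O_E\Bigl(\frac p{\log p}\Bigr).$$
Hence for every CM elliptic curve over $\bbQ$ and every $\epsilon>0$, we have $t_p\leq(\frac12+\epsilon)p$ for all sufficiently large primes $p$.
\end{theorem}

The global input is Rubin's theorem, which we rewrite as an identity of determinants, in the manner of Kato \cite{Kato} and Perrin-Riou \cite{PeR}. In this form it survives any base change. The local input is Theorem \ref{reciprocity}, which says that the functional defining $\cL_p$ generates $H^1_\an$ at every point of $\fX_i$ and to every order.

The dimension of $H^1_\an$ for a character is known from Fourquaux--Xie \cite{FX} and Berger \cite{Be}. Big exponential and regulator maps for $F$-analytic representations were constructed by Berger--Fourquaux \cite{BF} and Schneider--Venjakob \cite{SV2}, and Manji \cite{Ma} used the latter to bound Selmer groups for $\mathrm{GU}(2,1)$. To obtain an equality of divisors, we need to know in addition that the functional has no zeros on the local units. This is proved in \S3.

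\section{The $p$-adic $L$-function of Schneider and Teitelbaum}

We identify the formal group of $E$ over $\cO$, by a strict isomorphism, with the Lubin--Tate group $\cG$ for which $[\pi](t)=\pi t+t^q$. We denote its addition by $\oplus$ and its logarithm by $\lambda$. We put $\partial=\lambda'(t)^{-1}d/dt$ and $R=\cO[[t]]$. The extension $K_\infty=K(E[p^\infty])$ of $K$ is totally ramified at $p$, and locally it is the Lubin--Tate tower $F_\infty/F$.

The period $\varpi\in\bbC_p$ is chosen so that $\exp(\varpi\lambda(t))-1$ generates $\Hom(\cG,\widehat{\mathbb G}_m)$ over $\cO_{\bbC_p}$. The group $G_F$ acts on $\varpi$ by $\chi_{\mathrm{cyc}}\kappa^{-1}$. By the Weil pairing, $\chi_{\mathrm{cyc}}=\kappa\cdot\iota\kappa$, so that
\begin{equation}\label{period}
\sigma(\varpi)=\iota(\kappa(\sigma))\,\varpi\qquad(\sigma\in G_F).
\end{equation}

\begin{theorem}[Schneider--Teitelbaum {\cite[\S\S 2--4]{ST}}]\label{fourier}
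i) For $h\in R$ there is a unique locally $F$-analytic $\bbC_p$-valued distribution $\mu_h$ on $\cO$ such that
$$h(t)=\int_\cO\exp(y\varpi\lambda(t))\,d\mu_h(y).$$
ii) Let $\phi:\cO\to\bbC_p$ be locally $F$-analytic, and put $a_n=\int\phi\,d\mu_{t^n}$. Then $|a_n|\leq Cr^n$ for some $C$ and some $r<1$, and $\int\phi\,d\mu_h=\sum a_nh_n$ for $h=\sum h_nt^n$. If all $a_n$ vanish, then $\phi=0$. \\
iii) The curve $\fX_i$ is an increasing union of $F$-affinoids which become closed discs over $\bbC_p$. For a distribution $\mu$ on $\cO^\times$, the function $\chi\mapsto\int\chi\,d\mu$ is rigid analytic on $\fX_i$ over $\bbC_p$.
\end{theorem}

Three rules follow from i). First, $\int y^n d\mu_h=\varpi^{-n}\partial^nh(0)$. Second, $\mu_{h\circ[a]}$ is the image of $\mu_h$ under multiplication by $a$. Third, the restriction of $\mu_h$ to $\pi\cO$ corresponds to $q^{-1}\sum_{s\in\cG[\pi]}h(t\oplus s)$.

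Let $U_\infty$ be the inverse limit of the principal units in $F_\infty/F$. For $u\in U_\infty$, let $f_u\in R^\times$ be its Coleman power series with respect to a fixed generator of the Tate module \cite[I.2]{dS}. We put $h_u=\partial\log f_u$ and extend this $\cO$-linearly to $U_\infty\otimes_{\bbZ_p}\cO$. Then
\begin{equation}\label{coleman}
\sum_{s\in\cG[\pi]}h_u(t\oplus s)=\pi h_u([\pi]t),\qquad
h_{\sigma u}=\kappa(\sigma)\,h_u\circ[\kappa(\sigma)].
\end{equation}

Let $\Lambda$ be the $\omega^i$-component of $\cO[[G]]$. It is a power series ring in two variables over $\cO$, and we denote its maximal ideal by $\fm$. Let $U$ be the $\omega^i$-component of $U_\infty\otimes_{\bbZ_p}\cO$. For $u\in U$ and $\chi\in\fX_i(\bbC_p)$, we define
$$\Col(u)(\chi)=\int_{\cO^\times}\chi(y)y^{-1}d\mu_{h_u}(y),\qquad \delta_k(u)=\partial^{k-1}h_u(0).$$
By (\ref{coleman}) and continuity, $\Col$ is a $\Lambda$-linear map from $U$ to the rigid analytic functions on $\fX_i$ over $\bbC_p$, and
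\begin{equation}\label{colk}
\Col(u)(\kappa^k)=\left(1-\frac{\pi^k}q\right)\varpi^{1-k}\delta_k(u)
\qquad(k\geq1,\ k\equiv i\bmod q-1).
\end{equation}

We recall the standard facts on elliptic units; see \cite[\S7]{Ru3}, \cite[Chapter II]{dS} and \cite[\S7]{Ru2}. Let $f$ be a generator of $\ff$. To each ideal $\fa\neq\cO_K$ prime to $6\ff$ is attached a rational function $\Theta_\fa$ on $E/K$, denoted by $\Lambda_{E,\fa}$ in \cite{Ru3}. At every prime not dividing $6\fa\ff$, its expansion on the formal group is an invertible integral power series. For $k\geq 1$ prime to $\#\cO_K^\times$, the conductor of $\psi^k$ is $\ff$, and
\begin{equation}\label{damerell}
\partial^k\log\Theta_\fa(0)=\pm12f^k\bigl(N\fa-\psi(\fa)^k\bigr)c_k,
\end{equation}
with a sign independent of $k$.

If $\fa$ is prime to $p$, then $\Theta_\fa$ is the Coleman power series of a norm compatible system of elliptic units. Let $e_\fa$ be the projection of this system to $U$. The elements $e_\fa$ generate the $\omega^i$-component $\mathcal C$ of the module of elliptic units, and
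$$(N\mathfrak b-\sigma_{\mathfrak b})e_\fa=(N\fa-\sigma_\fa)e_{\mathfrak b},$$
where $\sigma_\fa$ is the Artin symbol. Since $i$ is odd, $\omega^i$ differs from $\chi_{\mathrm{cyc}}|_\Delta=\omega^{p+1}$. Hence $N\fa-\sigma_\fa\in\Lambda^\times$ for some $\fa$. Dividing this $e_\fa$ by $\pm12\,\kappa^{-1}(f)(N\fa-\sigma_\fa)$, we obtain a generator $z$ of $\mathcal C$ such that
\begin{equation}\label{zeta}
\delta_k(z)=c_k\qquad(k\geq1,\ k\equiv i\bmod q-1).
\end{equation}
We put $\cL_p=\Col(z)$. It satisfies (\ref{interpolation}), and up to an invertible factor it is the function of \cite[\S5]{ST}. For $k\geq3$ the Euler product of $L(\overline\psi^k,k)$ converges absolutely, so $c_k\neq0$. In particular $\cL_p\neq0$.

\begin{lemma}\label{algebraic}
The zeros of $\cL_p$ are algebraic over $F$.
\end{lemma}
\begin{proof}
Let $\sigma\in G_F$ and $a=\iota(\kappa(\sigma))$. Apply $\sigma$ to the identity in Theorem \ref{fourier} i). By (\ref{period}), $\mu_h$ is the image of $\sigma(\mu_h)$ under multiplication by $a$. Hence
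$$\sigma(\cL_p(\chi))=a\,\chi^\sigma(a)^{-1}\cL_p(\chi^\sigma).$$
The zeros in each affinoid of Theorem \ref{fourier} iii) therefore form a finite $G_F$-stable set. The lemma follows from the theorem of Ax--Sen--Tate.
\end{proof}

Let $X$ be the $\omega^i$-component of $\Gal(M_\infty/K_\infty)\otimes_{\bbZ_p}\cO$, where $M_\infty$ is the maximal abelian pro-$p$ extension of $K_\infty$ unramified outside $S$. The inertia group in $G$ of a prime $v\mid\ff$ is a non-trivial subgroup of $\cO_K^\times$, so $\omega^i$ is non-trivial on it. It acts trivially on the inertia subgroups of $\Gal(M_\infty/K_\infty)$ above $v$, which are quotients of $\bbZ_p(1)$. Thus $X$ is unchanged if we allow ramification only at $p$. Class field theory gives an exact sequence
\begin{equation}\label{cft}
0\to\mathcal E\to U\to X\to Y\to0,
\end{equation}
where $\mathcal E$ and $Y$ are the $\omega^i$-components of the limits of the closures of the global units and of the $p$-class groups. Since $\omega^i$ is non-trivial on the decomposition group of $p$ in $\Delta$, the following theorem applies.

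\begin{theorem}[Rubin {\cite[Theorem 4.1]{Ru2}}]\label{rubin}
The $\Lambda$-modules $\mathcal E/\mathcal C$ and $Y$ are torsion and have the same characteristic ideal.
\end{theorem}

\section{Power series fixed by the trace}

The aim of this section is to show that the functions $\Col(u)$ for $u\in U$ have no common zero. We define operators $\varphi$ and $\Psi$ on $R$ by
$$\varphi(h)=h\circ[\pi],\qquad \varphi(\Psi h)=\pi^{-1}\sum_{s\in\cG[\pi]}h(t\oplus s).$$
The series $t\oplus s$ are the roots of $T^q+\pi T-\varphi(t)$. Newton's identities for their power sums give
\begin{equation}\label{newton}
\Psi(1)=q/\pi,\qquad \Psi(t^j)=0\quad(0<j<q-1),\qquad \Psi(t^{q-1})=1-q.
\end{equation}
We have $R=\bigoplus_{j<q}t^j\varphi(R)$ and $\Psi(h_1\varphi(h_2))=\Psi(h_1)h_2$. Hence $\Psi$ is well defined, and it is continuous for the $(p,t)$-adic topology.

The next lemma can be extracted from \cite{SV1}. We include a short proof.

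\begin{lemma}\label{onto}
The map $u\mapsto h_u$ sends $U_\infty\otimes_{\bbZ_p}\cO$ onto $R^{\Psi=1}$.
\end{lemma}
\begin{proof}
The image lies in $R^{\Psi=1}$ by (\ref{coleman}). Both modules are compact and $R^{\Psi=1}\cap pR=pR^{\Psi=1}$. So it is enough to show that the reductions of the $h_u$ span $\bbF_q[[t]]^{\Psi=1}$.

Consider the Cartier operator
$$\mathscr C\Bigl(\sum a_nt^n\Bigr)=\sum a_{pn+p-1}^{1/p}\,t^n.$$
By (\ref{newton}) we have $\Psi\equiv\mathscr C^2\bmod p$. Thus $\mathscr C$ is a semilinear involution of $\bbF_q[[t]]^{\Psi=1}$, and this space is spanned by the fixed points of $\mathscr C$. By Cartier's theorem, these are the series $g'/g$ with $g\in1+t\bbF_q[[t]]$. Every such $g$ is the reduction of some $f_u$, by Coleman's theory \cite[Chapter I]{dS}.

Finally, differentiating $\varphi(\lambda)=\pi\lambda$ gives $\lambda'(t^q)\equiv\lambda'(t)$, so $\lambda'\equiv1\bmod p$. Hence $h_u\equiv g'/g$.
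\end{proof}

\begin{proposition}\label{nonzero}
For every $\chi\in\fX_i(\bbC_p)$, there exists $u\in U$ such that $\Col(u)(\chi)\neq0$.
\end{proposition}
\begin{proof}
For $h\in R$ we put
$$g(h)=\int_{\cO^\times}\chi(y)y^{-1}d\mu_h(y).$$
By Theorem \ref{fourier} ii), we have $|g(h)|\leq C\Vert h\Vert_r$ for some $r<1$, where $\Vert h\Vert_r=\max_n|h_n|r^n$. We also have $g\circ\varphi=0$, since $\mu_{\varphi(h)}$ is supported on $\pi\cO$. The functional $u\mapsto g(h_u)$ is $\chi$-equivariant, so it factors through $U$. By Lemma \ref{onto}, it suffices to derive a contradiction from the assumption that $g$ vanishes on $R^{\Psi=1}$.

Put $\Phi(h)=(1-q)^{-1}t^{q-1}\varphi(h)$. Then $\Psi\Phi=1$ by (\ref{newton}), and $\Vert\Phi h\Vert_r\leq r^{q-1}\Vert h\Vert_r$. Hence
$$b(h)=\sum_{j\geq1}g(\Phi^jh)$$
converges, and $|b(h)|\leq C\Vert h\Vert_r$. Since $h-\Phi\Psi h$ is killed by $\Psi$, the series $\sum_{j\geq0}\Phi^j(h-\Phi\Psi h)$ converges to an element of $R^{\Psi=1}$. Applying $g$ to it, we find
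\begin{equation}\label{gb}
g(h)=b(\Psi h)-b(h)\qquad(h\in R).
\end{equation}
Replacing $h$ by $\varphi(h)$ gives
$$b(\varphi h)=(q/\pi)\,b(h).$$
In particular $b(1)=0$. The recursion $\varphi^{n+1}(t)=\pi\varphi^n(t)+\varphi^n(t)^q$ shows that $\Vert\varphi^n(t)\Vert_r=O(p^{-n})$. For $h\in t^2R$ we therefore have
$$|b(h)|=p^n|b(\varphi^nh)|\leq Cp^n\Vert\varphi^n(t)\Vert_r^2\longrightarrow0.$$
So $b(h)$ is a constant multiple of $\partial h(0)$. In other words, $b(h)=\beta\int_\cO y\,d\mu_h$ for some $\beta\in\bbC_p$.

Now let $h_1\in R$ and $h=qh_1-\pi\varphi\Psi h_1$. Then $\Psi h=0$, and $\mu_h$ is $q$ times the restriction of $\mu_{h_1}$ to $\cO^\times$. Thus (\ref{gb}) reads
$$\int_{\cO^\times}\bigl(\chi(y)y^{-1}+\beta y\bigr)\,d\mu_{h_1}(y)=0.$$
As $h_1$ is arbitrary, Theorem \ref{fourier} ii) gives $\chi(y)=-\beta y^2$ on $\cO^\times$. Hence $\chi=\kappa^2$, which is impossible because $i$ is odd.
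\end{proof}

\section{Analytic classes and the main conjecture}

We first put Rubin's theorem in a form which commutes with base change.

\begin{proposition}\label{structure}
i) For a compact $\Lambda$-module $N$, and also for $N=A_{x,n}$, restriction gives isomorphisms
$$H^1(F,N)\cong\Hom_\Lambda(U,N),\qquad H^1(G_{K,S},N)\cong\Hom_\Lambda(X,N).$$
ii) The module $U$ is free of rank $2$ over $\Lambda$. \\
iii) Let $d+1=\dim_{\bbF_q}H^1(G_{K,S},\bbF_q(\omega^i))$. There is an exact sequence
$$0\to\Lambda^d\xrightarrow{\ P\ }\Lambda^{d+1}\to X\to0$$
in which the entries of the matrix $P$ lie in $\fm$.
\end{proposition}
\begin{proof}
Let $\mathscr G$ be $G_F$ or $G_{K,S}$, and let $\mathscr H$ be the kernel of $\mathscr G\to G$. The group $\mathscr G$ has $p$-cohomological dimension at most $2$. Moreover $H^2(\mathscr H,\bbQ_p/\bbZ_p)=0$. In the local case this holds because $p^\infty$ divides $[F_\infty:F]$. In the global case it is the weak Leopoldt theorem, since $K_\infty$ contains $\mu_{p^\infty}$ \cite[\S10.3]{NSW}.

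As $\omega^i\neq1$, the $\omega^i$-component of $H_b(\mathscr H,\cO)$ thus vanishes for $b\neq1$. For $b=1$ we denote it by $M$. Then $M=U$ in the local case, by class field theory, and $M=X$ in the global case. For a finite $\Lambda$-module $N$, the spectral sequence
$$\Ext^a_{\cO[[G]]}(H_b(\mathscr H,\cO),N)\Longrightarrow H^{a+b}(\mathscr G,N)$$
gives $\Ext^a_\Lambda(M,N)\cong H^{a+1}(\mathscr G,N)$. We obtain i) by taking $a=0$, passing to the limit and, for $A_{x,n}$, inverting $p$.

Taking $N=\Lambda/\fm=\bbF_q(\omega^i)$, we see that the $a$-th term of a minimal free resolution of $M$ has rank $h^{a+1}$, where $h^a=\dim_{\bbF_q}H^a(\mathscr G,N)$. In both cases $h^0=0$, and $h^a=0$ for $a\geq3$. In the local case $h^2=0$ by duality, because $\omega^i\neq\omega^{p+1}$, and the Euler characteristic formula gives $h^1=2$. In the global case it gives $h^1-h^2=1$.
\end{proof}

We fix a basis of $U$, and we write $\det(u,u')$ for the determinant in this basis. We also fix a $\Lambda$-linear lift $u\mapsto\tilde u\in\Lambda^{d+1}$ of the map $U\to X$.

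\begin{proposition}\label{det}
There exists $\varepsilon\in\Lambda^\times$ such that
$$\det(P,\tilde u)=\varepsilon\det(z,u)\qquad\text{for all }u\in U.$$
\end{proposition}
\begin{proof}
Both determinants are linear forms on $U$ which vanish at $z\neq0$. So the formula holds with $\varepsilon$ in the fraction field of $\Lambda$. Choose $u$ with $\det(z,u)\neq0$. Since $\mathcal E/\Lambda z$ is torsion, we have $\mathcal E\cap\Lambda u=0$, and (\ref{cft}) gives an exact sequence of torsion modules
$$0\to\mathcal E/\mathcal C\to U/(\Lambda z+\Lambda u)\to X/\Lambda u\to Y\to0.$$
The two middle terms have square presentations with determinants $\det(z,u)$ and $\det(P,\tilde u)$. By Theorem \ref{rubin}, these generate the same ideal.
\end{proof}

We turn to the local condition. Let $\cA$ be the algebra of one of the affinoids in Theorem \ref{fourier} iii), with $G$ acting by the universal character $\chi_\cA$. By Proposition \ref{structure}, we have $H^1(F,A)=A^2$ for each quotient $A=A_{x,n}$ of $\cA$.

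\begin{lemma}\label{sen}
There is a matrix $\mathbf s$ over $\cA$ with two columns such that, for every quotient $A=A_{x,n}$ of $\cA$, the subspace $H^1_\an(F,A)$ is the kernel of $\mathbf s$ on $A^2$. Moreover, the semilinear representation $\bbC_p\otimes_{F,\iota}A$ of $G_F$ is trivial.
\end{lemma}
\begin{proof}
For large $N$, the map $a\mapsto\log\chi_\cA(\exp a)$ on $p^N\cO$ is $\bbZ_p$-linear. It is $\cO$-linear at each point, and $\cA$ is reduced, so it is $\cO$-linear. After increasing $N$, we thus have $w\in\cA$ with $\Vert p^Nw\Vert\leq p^{-1}$ and
$$\chi_\cA(a)=\exp(w\log a)\qquad(a\in1+p^N\cO).$$
Choose $\varpi_0$ algebraic over $F$ with $\varpi/\varpi_0\in1+p^N\cO_{\bbC_p}$. Put $F'=F(\varpi_0)$ and
$$e=\exp\bigl(\log(\varpi/\varpi_0)\otimes w\bigr)\in(\bbC_p\widehat\otimes_{F,\iota}\cA)^\times.$$
For $\sigma\in G_{F'}$, formula (\ref{period}) shows that $\kappa(\sigma)\in1+p^N\cO$ and that
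$$(\sigma\otimes1)(e)=(1\otimes\chi_\cA(\sigma))\,e.$$
So multiplication by $e$ carries the diagonal action of $G_{F'}$ on $\bbC_p\widehat\otimes_{F,\iota}\cA$ to the action on the first factor alone. The last assertion follows by Galois descent.

By Tate \cite[\S3.3]{Ta}, we have $H^1(F',\bbC_p)=F'\log\chi_{\mathrm{cyc}}$, and the higher cohomology vanishes. The differentials of the Banach complex of continuous cochains therefore have closed images, and its cohomology commutes with completed tensor products over $F$. Thus $e$ gives an isomorphism
$$H^1(F',\bbC_p\widehat\otimes_{F,\iota}\cA)\cong F'\otimes_{F,\iota}\cA\cong\cA^{[F':F]},$$
and compatibly the same with $A$ in place of $\cA$.

Let $\gamma:G_F\to U$ be a continuous cocycle corresponding to the identity of $U$ under Proposition \ref{structure} i). Sending $\ell\in\Hom_\Lambda(U,\cA)=\cA^2$ to the class of $\ell\circ\gamma$ defines an $\cA$-linear map $\mathbf s:\cA^2\to\cA^{[F':F]}$. Its reduction to $A$ is the natural map
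$$H^1(F,A)\to H^1(F',\bbC_p\otimes_{F,\iota}A).$$
Since restriction from $F$ to $F'$ is injective, its kernel is $H^1_\an(F,A)$.
\end{proof}

The following lemma is also a consequence of \cite{FX} and \cite{Be}. We prove it without $(\varphi,\Gamma)$-modules.

\begin{lemma}\label{proper}
For every closed point $x$ of $\fX_i$, we have $H^1_\an(F,V_x)\neq H^1(F,V_x)$.
\end{lemma}
\begin{proof}
Put $V=V_x$ and $V^*=\Hom_{\bbQ_p}(V,\bbQ_p)$. By Lemma \ref{sen}, there is a non-zero $G_F$-equivariant map $\eta:V\to\bbC_p$ which factors through $\bbC_p\otimes_{F,\iota}V$. We regard $\eta$ as an element of $H^0(F,\bbC_p\otimes_{\bbQ_p}V^*)$. Let $\delta$ denote the connecting maps obtained from
$$0\to\bbQ_p(1)\to(B^+_{\mathrm{cris}})^{\mathrm{Fr}=p}\to\bbC_p\to0,$$
where $\mathrm{Fr}$ is the crystalline Frobenius. If $\xi\in H^1_\an(F,V)$, then $\xi\cup\eta=0$ in $H^1(F,\bbC_p)$. Hence
$$\xi\cup\delta(\eta)=\pm\delta(\xi\cup\eta)=0.$$

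Suppose that every class is analytic. Then $\delta(\eta)=0$ by local duality, so $\eta$ lifts to a non-zero element of $D_{\mathrm{cris}}(V^*)^{\mathrm{Fr}=p}$. Since $F$ is unramified, $D_{\mathrm{cris}}(V^*)$ is a free module over $F\otimes_{\bbQ_p}A_{x,1}$. It is non-zero, so $V$ is crystalline.

On inertia, a crystalline character has the form $\kappa^a(\iota\kappa)^b$ with integers $a$ and $b$. Inertia surjects onto $G$ and our character is $F$-analytic, so the character is $\kappa^a$. The slope of $\mathrm{Fr}$ on $D_{\mathrm{cris}}(V^*)$ is then $a/2$, which forces $a=2$. This contradicts the fact that $i$ is odd.
\end{proof}

We will use the explicit reciprocity law of Wiles and Kato in the following form (\cite[Chapter II, \S2]{Kato}; see also \cite[\S8]{SV1}). \emph{For $k\geq1$, the class in $H^1(F,F(\kappa^k))$ given by the Coates--Wiles homomorphism $\delta_k$ lies in the Bloch--Kato subspace $H^1_f$.} The corresponding extension is Hodge--Tate, and its weights at $\iota$ are zero. It therefore splits after tensoring with $\bbC_p$ along $\iota$, and $\delta_k$ is an analytic class.

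\begin{theorem}\label{reciprocity}
Let $x$ be a closed point of $\fX_i$, and let $B$ be the completed local ring at $x$. \\
i) There is a surjective $B$-linear map $\ell:U\otimes_\Lambda B\to B$ such that $H^1_\an(F,A_{x,n})=A_{x,n}\ell$ for all $n$. \\
ii) Let $B'$ be the completed local ring of $\fX_i$ over $\bbC_p$ at a point above $x$. Then $\Col=\beta\ell$ for a unit $\beta$ of $B'$.
\end{theorem}
\begin{proof}
Take $\cA$ so large that its affinoid contains $x$ and infinitely many of the points $\kappa^k$ with $k\geq1$. We regard $\Col$ as a column vector with two entries in the Tate algebra $\cA\widehat\otimes_F\bbC_p$. By (\ref{colk}) and the reciprocity law, $\mathbf s\cdot\Col$ vanishes at all these points $\kappa^k$. Hence $\mathbf s\cdot\Col=0$. Since $\Col\neq0$, all $2\times2$ minors of $\mathbf s$ vanish.

By Lemma \ref{proper}, some row $(s_1,s_2)$ of $\mathbf s$ has an entry which is a unit of $B$. Every other row is then a $B$-multiple of this one. So over any $B$-algebra, the kernel of $\mathbf s$ is free with basis $\ell={}^t(s_2,-s_1)$. This proves i), and it shows that $\Col=\beta\ell$ for some $\beta\in B'$. By Proposition \ref{nonzero}, $\beta$ is a unit.
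\end{proof}

\begin{theorem}\label{main}
All zeros of $\cL_p$ on $\fX_i$ are algebraic over $F$. For each closed point $x$, there is a $B$-module $\mathscr X_x$ of finite length such that
$$\Sel_\an(A_{x,n})\cong\Hom_B(\mathscr X_x,A_{x,n})\quad\text{for all }n,\qquad
\operatorname{length}_B\mathscr X_x=\ord_x\cL_p.$$
In particular, $\Sel_\an(A_{x,n})$ has length $\ord_x\cL_p$ for all sufficiently large $n$.
\end{theorem}
\begin{proof}
The first assertion is Lemma \ref{algebraic}. Choose a basis $u_1,u_0$ of $U\otimes_\Lambda B$ with $\ell(u_1)=1$ and $\ell(u_0)=0$, and put
$$\mathscr X_x=(X\otimes_\Lambda B)/Bu_0.$$
A homomorphism $U\otimes_\Lambda B\to A_{x,n}$ is a multiple of $\ell$ exactly when it kills $u_0$. The formula for $\Sel_\an(A_{x,n})$ thus follows from Proposition \ref{structure} i) and Theorem \ref{reciprocity} i).

Over the discrete valuation ring $B$, the module $\mathscr X_x$ is presented by the square matrix $(P,\tilde u_0)$. The identity of Proposition \ref{det} extends $B$-linearly, and $z-\ell(z)u_1\in Bu_0$. Hence
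$$\det(P,\tilde u_0)=\varepsilon\det(z,u_0)=\varepsilon\det(u_1,u_0)\,\ell(z).$$
So the length of $\mathscr X_x$ is the valuation of $\ell(z)$. A uniformizer of $B$ is a uniformizer of $B'$, and $\cL_p=\beta\ell(z)$ by Theorem \ref{reciprocity} ii). This valuation is therefore $\ord_x\cL_p$, which is finite because $\cL_p\neq0$.
\end{proof}

In the next statement, dimensions are taken over the residue field at $x$.

\begin{corollary}\label{points}
i) We have $\ord_x\cL_p\geq\dim\Sel_\an(V_x)$, and $\cL_p(x)=0$ if and only if $\Sel_\an(V_x)\neq0$. \\
ii) If $x=\kappa^k\rho$ with $k\geq1$ and $\rho$ of finite order, then $\Sel_\an(V_x)=H^1_f(K,V_x)$. In particular, $\ord_\kappa\cL_p\geq\operatorname{corank}_\cO\Sel_{p^\infty}(E/K)$.
\end{corollary}
\begin{proof}
i) is the case $n=1$ of Theorem \ref{main}. For ii), the space $H^1_f(F,V_x)$ has dimension $1$. It consists of de Rham extensions, so it lies in $H^1_\an(F,V_x)$, which also has dimension $1$. For $v\mid\ff$ the character is ramified at $v$, so $H^1(K_v,V_x)=0$. Thus the two sets of local conditions agree. Finally, $V_\kappa$ is the rational Tate module of $E$.
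\end{proof}

\section{Relation to the work of Coates, Liang and Sujatha}

At an ordinary prime, Coates, Liang and Sujatha bound the Selmer corank by the valuation of $c_p$, using the congruence between $\psi$ and $\psi^p$. At an inert prime this congruence fails, and the next power of $\psi$ congruent to $\psi$ is $\psi^{q}$. However, the reductions of $\psi$ and $\psi^p$ are conjugate over $\bbF_p$, a fact which already enters Robert's Kummer criterion \cite{Ro}. Combined with Proposition \ref{det}, it shows that $c_p$ still controls the Selmer group.

\begin{proposition}\label{bound}
We have $\dim_{\bbF_q}\Sel_p(E/K)\leq1+\ord_p(c_p)$.
\end{proposition}
\begin{proof}
We take $i=p$. The map $a\mapsto a^p$ is a Galois equivariant additive bijection from $E[p]=\bbF_q(\omega)$ to $\bbF_q(\omega^p)$. Hence, with $d$ as in Proposition \ref{structure},
$$d+1=\dim_{\bbF_q}H^1(G_{K,S},E[p])\geq\dim_{\bbF_q}\Sel_p(E/K).$$
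The entries of $P$ lie in $\fm$, so Proposition \ref{det} gives $\det(z,u)\in\fm^d$ for all $u\in U$. In other words, $z\in\fm^dU$. The map $\delta_p:U\to\cO$ is linear with respect to $\kappa^p:\Lambda\to\cO$, which sends $\fm$ to $p\cO$. By (\ref{zeta}), we obtain $c_p=\delta_p(z)\in p^d\cO$.
\end{proof}

The size of $c_p$ alone would give the bound $(1+\epsilon)p$. As in \cite{CLS2}, we gain a factor $2$ from the divisibility of $c_p$ by the other inert primes. We use the following estimate, which goes back to Katz \cite{Ka2}.

\begin{lemma}[Bannai--Kobayashi {\cite[Propositions 3.3 and 3.5]{BK}}]\label{katz}
Let $l$ be an odd prime, and consider a Lubin--Tate group of the unramified quadratic extension of $\bbQ_l$, with invariant derivation $\partial$. For every integral power series $h$, we have
$$\ord_l\bigl(\partial^nh(0)\bigr)\geq\frac{nl}{l^2-1}-1.$$
\end{lemma}

\begin{theorem}\label{sha}
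As $p$ runs over the inert primes $p\geq5$ of good reduction, we have
$$\dim_{\bbF_q}\Sel_p(E/K)\leq1+\ord_p(c_p)\leq\frac p2+O_E\Bigl(\frac p{\log p}\Bigr).$$
For every CM elliptic curve over $\bbQ$ and every $\epsilon>0$, we have $t_p\leq(\frac12+\epsilon)p$ for all sufficiently large primes $p$.
\end{theorem}
\begin{proof}
Fix a split prime $\fa$ not dividing $6\ff$, independently of $p$. Put $h=\partial\log\Theta_\fa$ and $b_p=\partial^{p-1}h(0)\in K$. By (\ref{damerell}), we have $b_p\neq0$ and $\ord_p(c_p)\leq\ord_p(b_p)$. Since $|L(\overline\psi^p,p)|\leq\zeta_K(5/2)$, the complex absolute value satisfies
\begin{equation}\label{upper}
\log|b_p|_\infty\leq p\log p+O(p).
\end{equation}

At primes not dividing $6\fa\ff$, the expansion of $h$ is integral, and so is $b_p$. At each of the finitely many other primes $v$, the expansion of the rational function $h$ has a positive radius of convergence, and $\partial$ has integral coefficients. Hence $\ord_v(b_p)\geq-O(p)$. For inert $l\nmid6\ff$, Lemma \ref{katz} gives $\ord_l(b_p)\geq(p-1)/l-1$.

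We apply the product formula, together with the estimates of Chebyshev and of Mertens for arithmetic progressions. With $l$ running over the inert primes less than $p$, we get
\begin{align*}
\log|b_p|_\infty&\geq\ord_p(b_p)\log p+\sum_{l}\Bigl(\frac{p-1}l-1\Bigr)\log l-O(p)\\
&\geq\ord_p(b_p)\log p+\frac p2\log p-O(p).
\end{align*}
Together with (\ref{upper}) and Proposition \ref{bound}, this proves the first assertion.

Now let $E$ be a CM elliptic curve over $\bbQ$. Since $t_p$ is an isogeny invariant, we may assume that $E$ has complex multiplication by $\cO_K$. For inert $p$, complex conjugation acts semilinearly on $\Sel_p(E/K)$, with fixed space $\Sel_p(E/\bbQ)$. Hence
$$\operatorname{rank}E(\bbQ)+t_p\leq\dim_{\bbF_p}\Sel_p(E/\bbQ)=\dim_{\bbF_q}\Sel_p(E/K).$$
This gives the second assertion for inert primes. For split primes it is the theorem of \cite{CLS2}.
\end{proof}

\end{document}
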